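\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Charging energy of negative ions]{The charging energy of negative ions in Schr\"odinger theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the many-body Schr\"odinger operator of $N$ electrons around a nucleus of charge $Z$. Once $N-Z$ exceeds a constant depending only on $\eps$, this operator lies above its ground state energy by at least $(1-\eps)(N-Z)^2/(2L)$, where $L$ is one plus the distance of the outermost electron from the nucleus. This is the charging energy of a classical conducting sphere, and the factor $1/2$ is optimal. The inequality is a sharp quantitative form of the ionization conjecture, and it extends to molecules. Thomas--Fermi theory is not used. Instead, we remove electrons with probabilities given by the equilibrium measure of their configuration, and we prove a maximum principle for pinned electrons.
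\end{abstract}

\maketitle

\section{Introduction}

A nucleus of charge $Z$ holds on to hardly more than $Z$ electrons. The usual explanation is electrostatic: an ion of net charge $-Q$ and radius $L$ should store the energy $Q^2/(2L)$ of a charged sphere, and it can release this energy by emitting electrons. It is hard to turn this into a proof, because the total energy is of order $Z^{7/3}$ and is not known to anything like the required accuracy. The ionization conjecture is the qualitative consequence that at most $Z+C$ electrons are bound; see \cite{LieSei,Nam-22}. It was first established in approximate theories, among them Thomas--Fermi \cite{LieSim}, Thomas--Fermi--von Weizs\"acker \cite{BenLie-85} and Hartree--Fock theory \cite{Sol-91,Sol-03}. Frank, Nam and Van Den Bosch added Thomas--Fermi--Dirac--von Weizs\"acker theory \cite{FNV-TFDW} and M\"uller theory \cite{FNV}. For the Schr\"odinger equation the known bounds were $2Z+1$ \cite{Lieb}, improvements of its slope \cite{Nam-12,HPS}, and $Z+O(Z^{5/7})$ \cite{FefSec,SSS}, until a recent preprint of OpenAI \cite{OpenAI} excluded strict binding for $N>Z+C$. In this paper we prove the electrostatic explanation itself, as an operator inequality with the classical constant.

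Let the nuclear charge be a non-negative measure $\nu$ on $\R^3$ with compact support and total mass $Z\in(0,\infty)$, and put $V=\nu*|x|^{-1}$. An atom corresponds to $\nu=Z\delta_0$. The Hamiltonian
$$
H_N=\sum_{j=1}^N\big(-\Delta_j-V(x_j)\big)+\sum_{i<j}\frac1{|x_i-x_j|}
$$
acts on $\bigwedge^NL^2(\R^3;\mathbb C^2)$. (Any other fixed number of spin states would do.) Its ground state energy $E(N)=\inf\operatorname{spec}H_N$, with $E(0)=0$, is non-increasing in $N$. For a configuration $X=(x_1,\dots,x_N)$ we write
$$
|X|_\infty=\max_j|x_j|,\qquad L=L(X)=1+|X|_\infty .
$$
Functions of $X$ act by multiplication, and operator inequalities are meant in the sense of quadratic forms.

\begin{theorem}[Charging energy]\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C_\eps$, depending only on $\eps$, with the following property. If $R\ge1$, $\supp\nu\subset\{|x|\le R\}$ and $N\ge Z+C_\eps R$, then
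\begin{equation}\label{eq:main}
H_N\ge E(N)+(1-\eps)\,\frac{(N-Z)^2}{2L}.
\end{equation}
For every atom and every such $N$, the inequality is false if $1-\eps$ is replaced by a number larger than $1$.
\end{theorem}

The bound \eqref{eq:main} applies to all states, whatever their energy and spatial extent. Its last term is strictly positive, so together with the HVZ theorem it gives

\begin{corollary}[Ionization bound]\label{cor:ion}
There is a universal constant $C$ such that, with $R$ as above and $N\ge Z+CR$, one has $E(N)=E(N-1)$ and $H_N$ has no ground state.
\end{corollary}

For atoms, the equality $E(N)=E(N-1)$ is due to \cite{OpenAI}. That work does not exclude ground states at the threshold, which is part of the conjecture as formulated in \cite{Nam-22}.

The proofs in \cite{Sol-91,Sol-03,FNV-TFDW,FNV,OpenAI} compare the system with Thomas--Fermi theory on a long sequence of length scales. We use no semiclassical asymptotics. Theorem \ref{thm:main} is deduced from two inequalities that hold for every $\nu$. To state the first, let $\capa(X)$ be the Newtonian capacity of the union of the closed unit balls centered at $x_1,\dots,x_N$. This is the supremum of the masses of non-negative measures on that union whose potential is at most $1$ everywhere. In particular $1\le\capa(X)\le L(X)$.

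\begin{theorem}[Coulomb barrier]\label{thm:barrier}
There is a universal constant $W\ge1$ such that for all $\nu$ and all $N\ge Z$,
\begin{align}
H_N&\ge E(N-1)+\frac{N-Z}{\capa(X)}-W,\label{eq:barrier}\\
H_N&\ge E(N)+\frac{(N-Z)^2}{2\capa(X)}-W(N-Z+1).\label{eq:capacitor}
\end{align}
\end{theorem}

Thus, up to a universal work function, any arrangement of nuclei and electrons is at least as hard to charge as a conductor having the shape of the electron cloud. For $N=Z$, \eqref{eq:barrier} bounds the ionization energy of every neutral system by $W$. For atoms such a bound was obtained in \cite{OpenAI}.

The second inequality concerns electrons that are pinned at given points, so that they have no kinetic energy and are exempt from the Pauli principle. Put $d(y)=\dist(y,\supp\nu)$.

\begin{theorem}[Pinned electrons]\label{thm:pin}
There is a universal constant $C$ such that for all $\nu$, all $n\ge0$ and all distinct $y_1,\dots,y_k\notin\supp\nu$,
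$$
H_n-\sum_{l=1}^k\phi(y_l)+\sum_{l<m}\frac1{|y_l-y_m|}\ \ge\ E(n+k)-C\sum_{l=1}^k\Big(\frac1{d(y_l)^4}+\frac1{d(y_l)^2}\Big),
$$
where $\phi(y)=V(y)-\sum_{j=1}^n|y-x_j|^{-1}$.
\end{theorem}

The term $d^{-4}$ is a many-body version of Sommerfeld's bound on the Thomas--Fermi potential (see \cite{Sol-03}), and we prove it, like that bound, by a maximum principle. In one step of the proof we record the positions of the electrons in a ball and put a new electron into the resulting hole. A construction of this kind is also used in \cite{OpenAI}.

Let us describe the idea behind Theorem \ref{thm:barrier}. In the method of Benguria and Lieb \cite{Lieb}, the $i$-th electron is removed with weight $|x_i|$, and this loses a constant fraction of $Z$. We let the weight $w_i$ depend on the whole configuration. Roughly speaking, it is the charge that the $i$-th electron would carry if the electron cloud were a conductor at potential $1$. By Green's reciprocity, the weighted sum of the potentials felt by the electrons is then at most $Z-N$, up to local terms. The inner electrons are shielded, so they carry almost no weight and have almost no influence on the other weights. The remaining error is $O(a^{-2})$ per unit weight, where $a$ is the radius of a ball containing $M$ electrons. The Pauli principle supplies a kinetic energy $M^{2/3}a^{-2}$, which wins when $M$ is a large constant.

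This argument has several ancestors. Partitions of unity that select one electron go back to Sigal \cite{Sigal}, and Lieb, Sigal, Simon and Thirring \cite{LSST} used potential theory to make the selection. Baxter \cite{Baxter} applied the sweeping of charges to stability of matter, and the local use of the Pauli principle originates with Dyson and Lenard \cite{DysLen}. Our weights can be regarded as a many-body dual of the subharmonicity argument of Benguria and Lieb \cite{BenLie-85}.

Three comments on the scope of the results are in order.
\begin{enumerate}
\item Theorem \ref{thm:main} is false for bosons \cite{BenLie-83}. The only step of the proof that fails for them is Lemma \ref{lem:pauli}.
\item For $K$ nuclei of charges at least $1$, the excess charge is bounded by $CK$ in \cite{OpenAI}. Corollary \ref{cor:ion} is stronger for compact molecules, where $R\sim K^{1/3}$, and weaker for widely separated nuclei.
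\item Our constants could be computed from the proofs, but they would be very large. We do not prove that there are at most one or two excess electrons, as experiments suggest.
\end{enumerate}

\emph{Convention.} The letters $C$ and $c$ denote positive universal constants, and $f\asymp g$ means $cg\le f\le Cg$. Balls $B(x,s)$ are open. For a given wave function $\Psi$ we write $\langle F\rangle=\int F|\Psi|^2$, with spins summed. For functions of $X$, $\nabla$ is the gradient in $\R^{3N}$ and $\nabla_i$ is the gradient in $x_i$.

\section{Localizing wave functions}

We recall three standard tools. Let $X^{(i)}$ be the configuration $X$ without $x_i$, let $H^{(i)}$ be the operator $H_{N-1}$ acting on $X^{(i)}$, and put
$$
\phi_i(y)=V(y)-\sum_{j\ne i}\frac1{|y-x_j|}.
$$
Suppose that $J_1,\dots,J_N$ are real Lipschitz functions with $\sum_iJ_i^2=1$ on the support of $\Psi$, and that $J_i$ is symmetric in $X^{(i)}$. Then $J_i\Psi$ is antisymmetric in the particles other than $i$, and the IMS formula reads
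\begin{equation}\label{eq:IMS}
\begin{split}
\langle\Psi,H_N\Psi\rangle={}&\sum_i\langle J_i\Psi,H^{(i)}J_i\Psi\rangle+\sum_i\|\nabla_i(J_i\Psi)\|^2\\
&-\Big\langle\sum_iJ_i^2\phi_i(x_i)+\sum_i|\nabla J_i|^2\Big\rangle .
\end{split}
\end{equation}
If $J_i=g_i(\sum_jg_j^2)^{-1/2}$, then
\begin{equation}\label{eq:normalize}
\sum_i|\nabla J_i|^2\le\Big(\sum_jg_j^2\Big)^{-1}\sum_i|\nabla g_i|^2 .
\end{equation}

Next, by Newton's theorem, the potential of a radial probability measure supported in $\{|x|\le s\}$ is at most $|x|^{-1}$, with equality for $|x|\ge s$.

Finally, the Lieb--Thirring inequality \cite{LieThi} states that $\operatorname{Tr}(-\Delta\gamma)\ge c\int\rho_\gamma^{5/3}$ for operators $0\le\gamma\le1$ on $L^2(\R^3;\mathbb C^2)$. Let $\Phi$ be antisymmetric and let $0\le\chi\le1$ be a Lipschitz function supported in a ball of radius $s$. Apply the inequality to $\|\Phi\|^{-2}\chi\gamma_\Phi\chi$, where $\gamma_\Phi$ is the one-body density matrix, and use H\"older's inequality. If $\sum_j\chi(x_j)^2\ge m$ wherever $\Phi\ne0$, the result is
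\begin{equation}\label{eq:LT}
\sum_j\|\nabla_j(\chi(x_j)\Phi)\|^2\ge c\,m^{5/3}s^{-2}\|\Phi\|^2 .
\end{equation}

\section{Pinned electrons}

\begin{proof}[Proof of Theorem \ref{thm:pin}]
By \cite[Chapter VI, Theorem 2]{Stein} there is a smooth function $\tilde d\asymp d$ on $\R^3\setminus\supp\nu$ with $|\nabla\tilde d|\le C$ and $|\nabla^2\tilde d|\le C/d$. For $\tau>0$ and a large universal constant $A$, chosen below, put
$$
S=A\big(\tilde d^{\,-4}+\tilde d^{\,-2}\big)+\tau .
$$
Fix $N$. By a \emph{pinned state} we mean a decomposition $N=n+k$, distinct points $y_1,\dots,y_k\notin\supp\nu$ and a normalized antisymmetric $n$-electron function $\Psi\in H^1$. Its energy is
$$
\Big\langle\Psi,\Big(H_n-\sum_l\phi(y_l)\Big)\Psi\Big\rangle+\sum_{l<m}\frac1{|y_l-y_m|}+\sum_lS(y_l).
$$
Let $e$ be the infimum of this energy over all pinned states, with all values of $k$ allowed. It is finite, because $S-V\ge S-Z/d$ is bounded below. We claim that $e=E(N)$. The theorem then follows by letting $\tau\to0$.

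It suffices to show that, for small $\eps>0$, every pinned state of energy at most $e+\eps$ has $k=0$. Suppose that $k\ge1$. Let $y=y_1$ and $s=10\,S(y)^{-1/2}$, and let $\rho$ be the density of $\Psi$. Since $s\le CA^{-1/2}d(y)$, we have $2s\le d(y)/2$ for large $A$. On $B(y,2s)$ the function $V$ is therefore harmonic, $S\le CS(y)$, and $|\nabla^2S|\le CS(y)d(y)^{-2}$.

\smallskip\noindent
\textbf{Step 1.} \emph{There are few electrons near $y$.} Moving $y_1$ lowers the energy by at most $\eps$. We average the new position over the sphere $\partial B(y,2s)$. By Newton's theorem the nuclear term is unchanged and the repulsion among the pinned electrons does not increase. Hence
$$
\int\Big(\frac1{|x-y|}-\frac1{2s}\Big)_+\rho(x)\dd x\le Cs^2S(y)d(y)^{-2}+\eps .
$$
Since $S(y)\ge cAd(y)^{-4}$ and $S(y)\ge\tau$, it follows that
\begin{equation}\label{eq:few}
p:=\int_{B(y,s)}\rho\le\frac{C}{S(y)^{1/2}d(y)^2}+2s\eps\le CA^{-1/2}+20\,\eps\,\tau^{-1/2}.
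\end{equation}

\smallskip\noindent
\textbf{Step 2.} \emph{We pin these electrons.} Choose $\chi_0^2+\chi_1^2=1$ with $\chi_1=1$ on $B(y,s/2)$, $\chi_1=0$ outside $B(y,s)$ and $|\nabla\chi_0|+|\nabla\chi_1|\le C/s$. For $I\subset\{1,\dots,n\}$ let
$$
\Psi_I=\Psi\prod_{i\in I}\chi_1(x_i)\prod_{j\notin I}\chi_0(x_j).
$$
Then $\sum_I|\Psi_I|^2=|\Psi|^2$, and the IMS error is at most $Cs^{-2}p$. We drop the kinetic energy of the particles in $I$, fix their positions and spins, and regard them as pinned. The new terms $S(x_i)$ add $\int S\chi_1^2\rho\le CS(y)p$ in total. After normalizing the slices of the $\Psi_I$, we have a probability distribution of pinned states with mean energy at most $e+\eps+CS(y)p$. In each of these states the wave function vanishes as soon as one of its variables lies in $B(y,s/2)$.

\smallskip\noindent
\textbf{Step 3.} \emph{We release the electron at $y$.} In each of these states, we replace the electron pinned at $y$ by a quantum electron with fixed spin in the Dirichlet ground state of $B(y,s/2)$. The supports are disjoint, so antisymmetrization produces no exchange terms. The orbital is radial, so by Newton's theorem the Coulomb energy does not increase. We gain $S(y)$ and pay the kinetic energy $4\pi^2s^{-2}\le\frac25S(y)$. The results are pinned states, and therefore
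$$
e\le e+\eps+\Big(Cp-\frac35\Big)S(y).
$$
By \eqref{eq:few} we can fix $A$ so that $Cp\le1/10$ for all small $\eps$. Then $\eps\ge S(y)/2\ge\tau/2$, which is false for small $\eps$.
\end{proof}

\section{The weights of a configuration}\label{sec:weights}

The construction depends on a large integer $M\ge2$ and a small number $\theta>0$, which will be fixed at the end of Section \ref{sec:barrier}. Until then, all constants are independent of $M$ and $\theta$, as well as of $N$, $X$ and $\nu$. We work on the open set $\cO\subset\R^{3N}$ of configurations whose points are distinct.

\subsection{The local length}
For $X\in\cO$ and $y\in\R^3$, let $r(y)$ be the largest $s\in(0,1]$ such that
\begin{equation}\label{eq:defr}
\#\{j:x_j\in B(y,s)\}<M\qquad\text{and}\qquad s\,\nu(B(y,s))\le1 .
\end{equation}
For fixed $X$ we have $\inf r>0$. If $r(y)<1$, then the closed ball $\overline B(y,r(y))$ contains at least $M$ electrons or has nuclear charge at least $1/r(y)$. By inclusion of balls, $r(y)$ is $1$-Lipschitz in $y$ and $1$-Lipschitz in $X$. With $\kappa=1/100$ we define
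\begin{equation}\label{eq:defa}
a(x)=\min_{y\in\R^3}\big(r(y)^2+\kappa^2|x-y|^2\big)^{1/2},\qquad a_i=a(x_i),\qquad B_i=B(x_i,a_i).
\end{equation}
Then $0<\inf r\le a\le r\le1$, and $a(x)$ is $\kappa$-Lipschitz in $x$ and $1$-Lipschitz in $X$. On the ball $B^*(x)=B(x,50a(x))$, the function $a$ lies between $a(x)/2$ and $3a(x)/2$. Thus $B^*(x)$ is covered by a bounded number of balls of radius $a(x)/2$ that satisfy \eqref{eq:defr}, and
\begin{equation}\label{eq:count}
\#\{j:x_j\in B^*(x)\}\le CM,\qquad\nu(B^*(x))\le\frac C{a(x)},\qquad\sum_i\1_{B_i}(x)\le CM .
\end{equation}
The third bound follows from the first, since $x\in B_i$ implies $x_i\in B^*(x)$.

\subsection{The screening function}
Fix a radial probability density $\eta\in C_c^\infty(B(0,1))$ and put $\eta_i(x)=a_i^{-3}\eta((x-x_i)/a_i)$. We define numbers $w_1,\dots,w_N$ and a function $u$ on $\R^3$ by
\begin{equation}\label{eq:defw}
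u=1-\sum_jw_j\,\eta_j*|x|^{-1},\qquad w_i=\frac{\theta a_i}M\int\eta_iu .
\end{equation}
This is the linear system
$$
\frac M{\theta a_i}\,w_i+\sum_jw_j\iint\frac{\eta_i(x)\eta_j(y)}{|x-y|}\dd x\dd y=1,
$$
whose matrix is positive definite. So there is a unique solution. It depends smoothly on $\theta$ and on the parameters $x_j,a_j$, and it tends to $0$ as $\theta\to0$. Permuting the electrons permutes the $w_i$ in the same way. The function $u$ is smooth, tends to $1$ at infinity and satisfies $\Delta u=4\pi\sum_iw_i\eta_i$.

\begin{lemma}[Positivity]\label{lem:positive}
If $\theta$ is smaller than a universal constant, then $0<u\le1$ and
\begin{equation}\label{eq:harnack}
|\nabla u|\le\frac{Cu}a,\qquad0\le\Delta u\le\frac{C\theta u}{a^2},\qquad w_i\asymp\frac\theta M\,a_i\,u(x_i).
\end{equation}
In particular $u\asymp u(x)$ on $B^*(x)$.
\end{lemma}

\begin{proof}
Harnack's inequality and the interior gradient estimate \cite[Theorems 8.20 and 3.9]{GilTru} provide a universal constant $\Lambda$ such that
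\begin{equation}\label{eq:gradient}
v>0\ \text{ and }\ 0\le\Delta v\le s^{-2}v\ \text{ in }B(x,s)\quad\Longrightarrow\quad|\nabla v(x)|\le\Lambda v(x)/s .
\end{equation}
Fix $X$. Let $\Theta$ be the set of $\theta\in[0,\theta_0]$ for which $|\nabla u|\le2\Lambda u/a$ on $\R^3$, where $u=1$ for $\theta=0$. Both $u$ and $\nabla u$ are continuous in $\theta$ in the supremum norm. Hence $\Theta$ is closed, and it contains $0$.

Let $\theta\in\Theta$. Then $u\ge0$, and Gronwall's inequality together with $u(\infty)=1$ gives $\inf u>0$. Therefore $w_i\ge0$ and $u\le1$. Integrating the gradient bound shows that $u\asymp u(x)$ on $B^*(x)$, which gives the last relation in \eqref{eq:harnack}. The second relation follows from this and \eqref{eq:count}. If $\theta_0$ is a sufficiently small universal constant, then \eqref{eq:gradient} applies with $s=a(x)$ and yields $|\nabla u|\le\Lambda u/a$. Since $\inf(u/a)>0$, this improvement shows that $\Theta$ is also open in $[0,\theta_0]$. Hence $\Theta=[0,\theta_0]$.
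\end{proof}

From now on $\theta$ is as small as this lemma requires. We put
$$
\cC=\sum_iw_i,\qquad J_i=\sqrt{w_i/\cC},\qquad D=\sum_i\frac{J_i^2}{a_i^2}.
$$
The $J_i$ are positive and locally Lipschitz on $\cO$, and $J_i$ is symmetric in $X^{(i)}$. The measure $\sum_iw_i\eta_i$ is supported in $\bigcup_iB(x_i,1)$ and has potential $1-u\le1$. Therefore
\begin{equation}\label{eq:cap}
\cC\le\capa(X).
\end{equation}

\subsection{The localization error}

\begin{lemma}\label{lem:error}
If $\theta$ is smaller than a universal constant, then $\sum_i|\nabla J_i|^2\le CD$ almost everywhere.
\end{lemma}

\begin{proof}
We regard the $x_i$ and $a_i$ in \eqref{eq:defw} as independent parameters. At their actual values we differentiate in an arbitrary direction $(\dot x_i,\dot a_i)_i$, and we denote this derivative by a dot. Put
$$
e_i=\frac{|\dot x_i|+|\dot a_i|}{a_i},\qquad f=\frac{\dot u}u,\qquad f_i=\frac1{|B_i|}\int_{B_i}f,\qquad q_i^2=\frac1{a_i}\int_{B_i}|\nabla f|^2,
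$$
with $q_i\ge0$. Then $|\dot\eta_i|\le Ce_ia_i^{-3}\1_{B_i}$, and $a_i^{-3}\int_{B_i}|f-f_i|^2\le Cq_i^2$ by Poincar\'e's inequality. Since $u\asymp u(x_i)$ on $B_i$, differentiation of \eqref{eq:defw} gives
\begin{equation}\label{eq:wdot}
\frac{\dot w_i}{w_i}=\frac{\dot a_i}{a_i}+\frac{\int\dot\eta_iu+\int\eta_iuf}{\int\eta_iu}=f_i+O(e_i+q_i).
\end{equation}
At infinity $f=O(|x|^{-1})$ and $|\nabla f|+|\nabla u|=O(|x|^{-2})$. Two integrations by parts thus yield
$$
\int u|\nabla f|^2+\int f\,\Delta(uf)-\frac12\int f^2\Delta u=0 .
$$
We insert $\Delta(uf)=4\pi\sum_i(\dot w_i\eta_i+w_i\dot\eta_i)$ and $\Delta u=4\pi\sum_iw_i\eta_i$. Then we use \eqref{eq:wdot} and
\begin{gather*}
\int\eta_if=f_i+O(q_i),\qquad\int\dot\eta_if=O\big(e_i(|f_i|+q_i)\big),\\
\int\eta_if^2=f_i^2+O\big(|f_i|q_i+q_i^2\big).
\end{gather*}
The main terms add up to $4\pi(1-\frac12)\sum_iw_if_i^2$. By the Schwarz inequality,
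$$
\int u|\nabla f|^2+\pi\sum_iw_if_i^2\le C\sum_iw_i(e_i^2+q_i^2).
$$
On the other hand, \eqref{eq:harnack} and \eqref{eq:count} imply
$$
\sum_iw_iq_i^2\le\frac{C\theta}M\sum_i\int_{B_i}u|\nabla f|^2\le C\theta\int u|\nabla f|^2 .
$$
For small $\theta$ we obtain $\sum_iw_i(f_i^2+q_i^2)\le C\sum_iw_ie_i^2$, and then by \eqref{eq:wdot}
$$
\sum_i\frac{\dot w_i^2}{w_i}\le C\sum_iw_i\,\frac{|\dot x_i|^2+\dot a_i^2}{a_i^2}.
$$
The map $X\mapsto a_i$ is $2$-Lipschitz, so $|\nabla a_i|\le2$ almost everywhere. Summing the last bound over the $3N$ coordinate directions gives $\sum_i|\nabla\sqrt{w_i}|^2\le C\sum_iw_ia_i^{-2}$. The lemma follows from \eqref{eq:normalize}.
\end{proof}

\section{The Coulomb barrier}\label{sec:barrier}

In this section we prove Theorem \ref{thm:barrier}, in the following form which can be iterated.

\begin{lemma}[Interior step]\label{lem:interior}
There is a universal constant $W\ge1$ with the following property. Let $N\ge Z$ and let $U$ be a bounded symmetric function of $N-1$ points such that $H_{N-1}\ge U$. Then
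$$
H_N\ge\min_iU(X^{(i)})+\frac{N-Z}{\capa(X)}-W .
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
The choice $U=E(N-1)$ gives \eqref{eq:barrier}. For \eqref{eq:capacitor}, start from $H_{\lfloor Z\rfloor}\ge E(N)$ and apply the lemma successively to $n=\lfloor Z\rfloor+1,\dots,N$ electrons. Use that $\capa(X^{(i)})\le\capa(X)$ and that the sum of $n-Z$ over these $n$ is at least $(N-Z)^2/2$.
\end{proof}

The complement of $\cO$ is a finite union of subspaces of codimension $3$, so $C_c^\infty(\cO)$ is dense in $H^1$. For the proof of Lemma \ref{lem:interior} we may therefore fix a normalized, smooth, antisymmetric $\Psi$ with compact support in $\cO$. We write
$$
T=\sum_i\|\nabla_i(J_i\Psi)\|^2,\qquad Y=\frac1\cC\int u\dd\nu\ \ge0 .
$$
The first lemma extracts the net charge from the potential energy. The next two bound the error $D$ in terms of $T$ and $Y$.

\begin{lemma}[Potential energy]\label{lem:potential}
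We have
$$
\Big\langle\sum_iJ_i^2\phi_i(x_i)\Big\rangle\le-\Big\langle\frac{N-Z}\cC+Y\Big\rangle+\frac T2+C\langle D\rangle+\frac{CM^2}{\theta^2}.
$$
\end{lemma}

\begin{proof}
Let $v_i=\eta_i*|x|^{-1}$ and $V_i=\int_{B_i}|x_i-z|^{-1}\dd\nu(z)$. By Newton's theorem and $v_i(x_i)\le C/a_i$,
$$
\phi_i(x_i)\le\int v_i\dd\nu+V_i-\sum_{j=1}^Nv_i(x_j)+\frac C{a_i}.
$$
We multiply by $w_i$ and sum over $i$. Since $\sum_iw_iv_i=1-u$, this gives
$$
\sum_iw_i\phi_i(x_i)\le Z-N-\int u\dd\nu+\sum_ju(x_j)+\sum_iw_i\Big(V_i+\frac C{a_i}\Big).
$$
By \eqref{eq:harnack}, $u(x_j)\le CM\theta^{-1}w_j/a_j$. Dividing by $\cC$ and using the Schwarz inequality, we find
$$
\sum_iJ_i^2\phi_i(x_i)\le-\frac{N-Z}\cC-Y+D+\frac{CM^2}{\theta^2}+\sum_iJ_i^2V_i .
$$

It remains to bound the last term. Fix $i$ and $z$, and put $\Phi=J_i\Psi$ and $\zeta=\min\{1,(2-|x_i-z|/a_i)_+\}$, so that $|\nabla_i\zeta|\le C/a_i$. The unit vector field $(x_i-z)/|x_i-z|$ has divergence $2/|x_i-z|$. An integration by parts therefore gives
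$$
\int\frac{\zeta|\Phi|^2}{|x_i-z|}\le\int\1(|x_i-z|\le2a_i)\Big(|\Phi||\nabla_i\Phi|+\frac C{a_i}|\Phi|^2\Big).
$$
We integrate with respect to $\nu$ and use \eqref{eq:count}:
$$
\langle J_i^2V_i\rangle\le C\int\Big(\frac{|\Phi||\nabla_i\Phi|}{a_i}+\frac{|\Phi|^2}{a_i^2}\Big)\le\frac12\|\nabla_i\Phi\|^2+C\Big\langle\frac{J_i^2}{a_i^2}\Big\rangle .
$$
Summing over $i$ completes the proof.
\end{proof}

We call the electron $i$ \emph{crowded} if $\overline B(x_i,10a_i)$ contains at least $M$ electrons, and we put
$$
D_{\rm cr}=\sum_{i\text{ crowded}}\frac{J_i^2}{a_i^2}.
$$
The length $a_i$ can be small although $i$ is not crowded, because there is a dense cluster or a strong nucleus some distance away. We now transfer the error to that cluster or nucleus.

\begin{lemma}\label{lem:transfer}
If $\theta$ is smaller than a universal constant, then $D\le CD_{\rm cr}+C\theta Y+16$ on $\cO$.
\end{lemma}

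\begin{proof}
Fix $X$. The set $\Omega=\{a<1/2\}$ is open and bounded. If $a_i\le1/4$, then $B_i\subset\Omega$ and $w_ia_i^{-2}\le C\theta M^{-1}\int_{B_i}ua^{-4}$. Hence, by \eqref{eq:count},
\begin{equation}\label{eq:transfer1}
\sum_i\frac{w_i}{a_i^2}\le C\theta\int_\Omega\frac u{a^4}+16\,\cC .
\end{equation}
Let $\Omega_0$ be the set of $x\in\Omega$ for which some minimizer $y$ in \eqref{eq:defa} satisfies $\kappa|x-y|\le2r(y)$.

\smallskip\noindent
\textbf{Step 1.} \emph{Reduction to $\Omega_0$.} We have $a^{-2}=\max_yf_y$ with $f_y(x)=(r(y)^2+\kappa^2|x-y|^2)^{-1}$, and
$$
\Delta f_y=\kappa^2f_y^2\;\frac{2\kappa^2|x-y|^2-6r(y)^2}{r(y)^2+\kappa^2|x-y|^2}.
$$
The fraction is always at least $-6$, and it is at least $2/5$ when $\kappa|x-y|\ge2r(y)$. Since $\inf r>0$, the Hessians of the $f_y$ are bounded uniformly in $x$ and $y$. So the compactly supported function $\psi=(a^{-2}-4)_+$ is semiconvex. It therefore has a second order Taylor expansion almost everywhere, and its distributional Laplacian is at least its pointwise Laplacian \cite[Sections 6.3 and 6.4]{EvaGar}. At a point of $\Omega$ it is touched from below by $f_y-4$ for any minimizer $y$. At all other points it is touched from below by $0$. Consequently
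$$
\Delta\psi\ge\kappa^2a^{-4}\big(\tfrac25\1_\Omega-7\,\1_{\Omega_0}\big)
$$
as distributions. We integrate this against $u$. By \eqref{eq:harnack},
$$
\int u\,\Delta\psi=\int\psi\,\Delta u\le C\theta\int_\Omega\frac u{a^4},
$$
so for small $\theta$ we obtain
\begin{equation}\label{eq:transfer2}
\int_\Omega\frac u{a^4}\le C\int_{\Omega_0}\frac u{a^4}.
\end{equation}

\smallskip\noindent
\textbf{Step 2.} \emph{Estimate on $\Omega_0$.} Let $x\in\Omega_0$, let $y$ be as in the definition of $\Omega_0$, and write $r=r(y)$. Then $r\le a(x)\le\sqrt5\,r$ and $|x-y|\le200r$. Moreover
$$
a(x)-\kappa|x-y|\ge(\sqrt5-2)r\ge r/5+\kappa r .
$$
Since $a$ is $\kappa$-Lipschitz, we have $r/5\le a\le Cr$ on the segment from $x$ to $y$ and on $\overline B(y,r)$. By \eqref{eq:harnack}, $u\asymp u(x)$ on $\overline B(y,r)$.

As $r<1$, there are two cases. In the first, $\overline B(y,r)$ contains at least $M$ electrons. All of them are crowded, because $2r\le10a_i$, and each satisfies $w_ia_i^{-5}\asymp\theta M^{-1}u(x)a(x)^{-4}$. In the second case $\nu(\overline B(y,r))\ge1/r$. In either case,
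\begin{align*}
\frac{\theta u(x)}{a(x)^4}&\le C\sum_{i\text{ crowded}}\frac{w_i}{a_i^5}\,\1(|x-x_i|\le Ca_i)\\
&\quad+C\theta\int\frac{u(z)}{a(z)^3}\,\1(|x-z|\le Ca(z))\dd\nu(z).
\end{align*}
We integrate over $x\in\Omega_0$, combine the result with \eqref{eq:transfer1} and \eqref{eq:transfer2}, and divide by $\cC$.
\end{proof}

\begin{lemma}[Pauli principle]\label{lem:pauli}
If $\theta$ is as in Lemma \ref{lem:error}, then $\langle D_{\rm cr}\rangle\le CM^{-2/3}\big(T+\langle D\rangle\big)$.
\end{lemma}

\begin{proof}
Fix Lipschitz functions $\alpha,\beta,\chi:[0,\infty)\to[0,1]$ as follows: $\alpha=1$ on $[\frac13,2]$ and $\alpha=0$ outside $[\frac14,3]$; $\beta=0$ on $[0,\frac12]$ and $\beta=1$ on $[1,\infty)$; $\chi=1$ on $[0,11]$ and $\chi=0$ on $[12,\infty)$. For $y\in\R^3$ and $s>0$ put $\chi_j=\chi(|x_j-y|/s)$ and
$$
F=\alpha\Big(\frac{a(y)}s\Big)\,\beta\Big(\frac1M\sum_j\chi_j^2\Big)\Big(\sum_j\chi_j^2J_j^2\Big)^{1/2}.
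$$
This is a symmetric, locally Lipschitz function of $X\in\cO$. So $F\Psi$ is antisymmetric, and \eqref{eq:LT} gives
\begin{equation}\label{eq:pauli1}
c\,M^{5/3}s^{-2}\langle F^2\rangle\le\sum_j\|\nabla_j(\chi_jF\Psi)\|^2 .
\end{equation}

Let $I_j$ be the indicator function of the conditions $|x_j-y|\le12s$ and $s/4\le a(y)\le3s$. If $I_j=1$, then $x_j\in B^*(y)$ and $a_j\asymp s$. There are at most $CM$ such indices, and by Lemma \ref{lem:positive} the corresponding $J_j$ are comparable to each other. Hence $F^2\le CMJ_j^2$ whenever $I_j=1$. The product of the first two factors of $F$ has gradient at most $C/s$, and therefore
$$
|\nabla F|^2\le C\sum_iI_i\big(s^{-2}J_i^2+|\nabla J_i|^2\big).
$$
From the identity
$$
\nabla_j(\chi_jF\Psi)=\frac{\chi_jF}{J_j}\nabla_j(J_j\Psi)+\Big(F\nabla_j\chi_j+\chi_j\nabla_jF-\frac{\chi_jF}{J_j}\nabla_jJ_j\Big)\Psi
$$
we now obtain
\begin{equation}\label{eq:pauli2}
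\sum_j|\nabla_j(\chi_jF\Psi)|^2\le CM\sum_jI_j\Big(|\nabla_j(J_j\Psi)|^2+\Big(\frac{J_j^2}{a_j^2}+|\nabla J_j|^2\Big)|\Psi|^2\Big).
\end{equation}

We integrate \eqref{eq:pauli1} with respect to $s^{-4}\dd y\dd s$. For every $X$ and $j$ we have $\iint I_j\,s^{-4}\dd y\dd s\le C$. By \eqref{eq:pauli2} and Lemma \ref{lem:error}, the integral of the right side is thus at most $CM(T+\langle D\rangle)$.

For the left side, let $i$ be crowded, $a_i\le s\le2a_i$ and $|y-x_i|\le a_i$. Then $\overline B(x_i,10a_i)\subset\overline B(y,11s)$ and $\frac13\le a(y)/s\le2$. So $\chi_i$ and the first two factors of $F$ equal $1$. It follows that $\iint s^{-6}F^2\dd y\dd s\ge cD_{\rm cr}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interior}]
By \eqref{eq:IMS} and Lemmas \ref{lem:error} and \ref{lem:potential},
$$
\langle\Psi,H_N\Psi\rangle\ge\Big\langle\min_iU(X^{(i)})+\frac{N-Z}\cC\Big\rangle+\frac T2+\langle Y\rangle-C_1\langle D\rangle-\frac{CM^2}{\theta^2}.
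$$
Here $\langle D\rangle$ is finite because $\Psi$ has compact support in $\cO$. For large $M$, Lemmas \ref{lem:transfer} and \ref{lem:pauli} imply
$$
\langle D\rangle\le C_2\big(M^{-2/3}T+\theta\langle Y\rangle+1\big).
$$
The constants $C_1$ and $C_2$ do not depend on $M$ or $\theta$. We fix $M$ and $\theta$ so that, in addition to the earlier requirements, $C_1C_2M^{-2/3}\le1/2$ and $C_1C_2\theta\le1$. The lemma now follows from \eqref{eq:cap} and $N\ge Z$.
\end{proof}

\section{Exterior estimate}

Lemma \ref{lem:interior} is effective when $L$ is small compared with $(N-Z)/W$. For larger $L$ we remove one of the distant electrons instead. The potential it feels contains multipoles of the inner electrons, which we control with Theorem \ref{thm:pin}. From now on $R\ge1$, $\supp\nu\subset\{|x|\le R\}$ and $0<\delta\le1/20$.

\begin{lemma}[Exterior step]\label{lem:exterior}
Let $t\ge1$ be an integer, $\ell\ge2R\delta^{-3}$, $E\le E(N-1+t)$ and $b\ge0$. Assume that $H_{N-1}\ge E+b/L$. If $\Psi\in H^1$ is antisymmetric and supported in $\{(1-\delta)\ell\le|X|_\infty\le\ell\}$, then
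$$
\langle\Psi,(H_N-E)\Psi\rangle\ge\Big\langle\Big(1-\frac{2R}{t\delta\ell}\Big)\frac bL+\frac{(1-7\delta)(N-Z)-Ct/\delta}\ell\Big\rangle .
$$
\end{lemma}

\begin{proof}
Put $R_1=2R$, $\lambda=1-7\delta$ and $h(z)=(1-R_1/|z|)_+$. Let $\omega$ be the uniform probability measure on the sphere $\{|y|=R_1\}$. In the first two steps we fix a point $x$ with $\delta\ell\le|x|\le\ell$, so that $R_1/|x|\le\delta^2$.

\smallskip\noindent
\textbf{Step 1.} \emph{Sweeping a charge onto the sphere.} The exterior Poisson measure
$$
P_x(\mathrm dy)=\frac{R_1(|x|^2-R_1^2)}{|x-y|^3}\,\omega(\mathrm dy)
$$
has mass $R_1/|x|$. Its potential at $z$ is $|x-z|^{-1}-G(x,z)$, where $G(x,z)=0$ for $|z|\le R_1$ and
$$
G(x,z)=\frac1{|x-z|}-\Big(|x-z|^2+\frac{(|x|^2-R_1^2)(|z|^2-R_1^2)}{R_1^2}\Big)^{-1/2}\quad\text{for }|z|\ge R_1 .
$$
We claim that
\begin{equation}\label{eq:green}
G(x,z)\ge(1-3\delta)\frac{h(z)}{|x-z|}.
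\end{equation}
Let first $R_1\le|z|\le\delta|x|$. Put $f(s)=1-(1+s)^{-1/2}$, $s=|z|^2/R_1^2-1$ and $\beta=(|x|^2-R_1^2)/|x-z|^2\ge1-3\delta$. Then $|x-z|G(x,z)=f(\beta s)$ and $h(z)=f(s)$. Since $f$ is concave and increasing with $f(0)=0$, this gives \eqref{eq:green}. If $|z|\ge\delta|x|$, we use that the bracket in the formula for $G$ is at least $(|x||z|/R_1-R_1)^2$. Then $1-|x-z|G(x,z)\le(\delta+\delta^2)/(1-\delta^3)\le3\delta$, and \eqref{eq:green} follows again.

The density of $P_x$ with respect to $\omega$ lies between $(1-3\delta^2)R_1/|x|$ and $2R_1/|x|$. Hence
$$
\sigma_x=P_x-\frac{\lambda R_1}\ell\,\omega
$$
is a non-negative measure. It has mass $m\in(0,R_1/|x|]$, and its potential is at most $2/|x|$. The potential of $R_1\omega$ is $1-h$, so for $x=x_i$ we have the identity
\begin{equation}\label{eq:sweep}
\phi_i(x_i)=\int\phi_i\dd\sigma_{x_i}-\frac\lambda\ell(N-1-Z)-\sum_{j\ne i}\Big(G(x_i,x_j)-\frac\lambda\ell h(x_j)\Big).
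\end{equation}

\smallskip\noindent
\textbf{Step 2.} \emph{The potential on the sphere.} We apply Theorem \ref{thm:pin} to $H^{(i)}$ with $t$ pinned electrons and average their positions independently with respect to $\sigma_x/m$. On the sphere $d\ge R\ge1$, so
$$
H^{(i)}-\frac tm\int\phi_i\dd\sigma_x+\frac{t(t-1)}{m|x|}\ge E-\frac{Ct}{R^2}.
$$
We multiply by $m/t$. Since $H^{(i)}\ge E$, $m\le2R/|x|$ and $|x|\ge\delta\ell$, we obtain
\begin{equation}\label{eq:multipole}
\int\phi_i\dd\sigma_x\le\frac{2R}{t\delta\ell}\,(H^{(i)}-E)+\frac{Ct}{\delta\ell}
\end{equation}
on antisymmetric functions of $X^{(i)}$.

\smallskip\noindent
\textbf{Step 3.} \emph{Choice of the electron.} We now use a new partition of unity. Let $g_j=\min\{1,(|x_j|/(\delta\ell)-1)_+\}$, $k=\sum_jg_j^2$ and $J_i=g_i/\sqrt k$. On the support of $\Psi$ we have $k\ge1$, and $J_i\ne0$ implies $\delta\ell\le|x_i|\le\ell$. Write $h_j=h(x_j)$ and note that $h_j\ge1-\delta^2$ whenever $|x_j|\ge\delta\ell$. By \eqref{eq:normalize} and $\ell\ge\delta^{-3}$,
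\begin{equation}\label{eq:exterror}
\sum_i|\nabla J_i|^2\le\frac2{\delta^2\ell^2}\sum_jh_j\le\frac{2\delta}\ell\sum_jh_j .
\end{equation}

To bound the repulsion we split $h_j=h_j(1-g_j^2)+h_jg_j^2$. If $g_j<1$, then $|x_i-x_j|\le(1+2\delta)\ell$. Thus
$$
\sum_iJ_i^2\sum_{j\ne i}\frac{h_j(1-g_j^2)}{|x_i-x_j|}\ge\frac{1-2\delta}\ell\sum_jh_j(1-g_j^2)-\frac1\ell .
$$
For the other part, spread the charge $g_j^2$ uniformly over $\partial B(x_j,\delta\ell)$. The resulting measure $\mu$ has mass $k$ and lies in a ball of radius $(1+\delta)\ell$, so $\iint|y-y'|^{-1}\dd\mu(y)\dd\mu(y')\ge k^2/((1+\delta)\ell)$. The self-interactions of the spheres contribute at most $k/(\delta\ell)$ to this integral. By Newton's theorem,
$$
\sum_iJ_i^2\sum_{j\ne i}\frac{h_jg_j^2}{|x_i-x_j|}\ge\frac{1-\delta^2}k\sum_{i\ne j}\frac{g_i^2g_j^2}{|x_i-x_j|}\ge\frac{1-\delta}\ell\,k-\frac1{\delta\ell}.
$$
We add the two bounds and use $k\ge\sum_jh_jg_j^2$ and \eqref{eq:green}. Since $(1-3\delta)(1-2\delta)\ge\lambda+2\delta$, the result is
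\begin{equation}\label{eq:repulsion}
\sum_iJ_i^2\sum_{j\ne i}\Big(G(x_i,x_j)-\frac\lambda\ell h_j\Big)\ge\frac{2\delta}\ell\sum_jh_j-\frac2{\delta\ell}.
\end{equation}

\smallskip\noindent
\textbf{Conclusion.} In \eqref{eq:IMS} we drop $\sum_i\|\nabla_i(J_i\Psi)\|^2$ and insert \eqref{eq:sweep}. We apply \eqref{eq:multipole} to $J_i\Psi$, with the position and spin of the $i$-th electron fixed. The first term on the right of \eqref{eq:repulsion} cancels the error \eqref{eq:exterror}. We are left with
\begin{align*}
\langle\Psi,(H_N-E)\Psi\rangle&\ge\Big(1-\frac{2R}{t\delta\ell}\Big)\sum_i\langle J_i\Psi,(H^{(i)}-E)J_i\Psi\rangle\\
&\quad+\frac{\lambda(N-Z)-Ct/\delta}\ell\,\|\Psi\|^2 .
\end{align*}
The first bracket is positive, and $H^{(i)}-E\ge b/L(X^{(i)})\ge b/L(X)$.
\end{proof}

\section{Proof of the main theorem}

We first combine the interior and the exterior step.

\begin{lemma}[Iterative step]\label{lem:step}
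There is a constant $C_\delta$, depending only on $\delta$, with the following property. Let $t\ge1$ be an integer, $Q=n-Z\ge C_\delta(R+t)$, $E\le E(n-1+t)$ and $b\ge0$. If $H_{n-1}\ge E+b/L$, then
$$
H_n\ge E+\frac1L\Big(\Big(1-\frac{2RW}{t\delta^2Q}\Big)b+(1-9\delta)Q\Big).
$$
\end{lemma}

\begin{proof}
Let $\ell_0=\delta Q/W$ and $\ell_m=(1-\delta)^{-m/2}\ell_0$. For large $C_\delta$ we have $\ell_0\ge2R\delta^{-3}$. Choose Lipschitz functions $\xi_m$ of $|X|_\infty$ with $\sum_{m\ge0}\xi_m^2=1$, such that $\xi_0$ is supported in $[0,\ell_0]$ and $\xi_m$ is supported in $[(1-\delta)\ell_m,\ell_m]$ for $m\ge1$. This can be done with IMS error
$$
\sum_m|\nabla\xi_m|^2\le\frac C{\delta^2L^2}\le\frac C{\delta^2L}.
$$

On the support of $\xi_0$ we have $L\le2\ell_0$, that is, $W\le2\delta Q/L$. Since $\capa(X)\le L$, Lemma \ref{lem:interior} bounds $H_n-E$ from below by $(b+(1-2\delta)Q)/L$ there.

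On the support of $\xi_m$ with $m\ge1$ we have $1/\ell_m\ge(1-\delta)/L$. For large $C_\delta$ the last numerator in Lemma \ref{lem:exterior} is positive. As $\ell_m\ge\ell_0$, that lemma bounds $H_n-E$ from below by
$$
\frac1L\Big(\Big(1-\frac{2RW}{t\delta^2Q}\Big)b+(1-8\delta)Q-\frac{Ct}\delta\Big).
$$
Finally $Ct/\delta+C/\delta^2\le\delta Q$ for large $C_\delta$, and the IMS formula gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ion}]
Let $\delta=\eps/20$.

\smallskip\noindent
\textbf{Absence of ground states.} We apply Lemma \ref{lem:step} with $t=1$, $b=0$ and $E=E(n)$. For $n-Z\ge2C_\delta R$ it gives
$$
H_n\ge E(n)+(1-9\delta)\frac{n-Z}L ,
$$
so $H_n$ has no ground state. By the HVZ theorem the essential spectrum of $H_n$ begins at $E(n-1)$, and therefore $E(n)=E(n-1)$. Any fixed choice of $\eps$ now gives Corollary \ref{cor:ion}.

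\smallskip\noindent
\textbf{Lower bound.} Let $t=\lceil RW\delta^{-3}\rceil$. Let $n_0$ be the smallest integer with $Q_0=n_0-Z\ge C_\delta(R+t)$, and with $Q_0\ge2C_\delta R$. Then $Q_0\le C'_\delta R$. By the first part, $E=E(n_0)$ is the minimum of all the $E(n)$, and $E(n)=E$ for $n\ge n_0$. We claim that for $n\ge n_0$,
$$
H_n\ge E+\frac{b_n}L,\qquad b_n=\frac{1-10\delta}2\big((n-Z)^2-Q_0^2\big).
$$
This is clear for $n=n_0$. Assume it for $n-1$ and put $Q=n-Z$. Since $b_{n-1}\le Q^2/2$, our choice of $t$ gives
$$
\frac{2RW}{t\delta^2Q}\,b_{n-1}\le\delta Q .
$$
Lemma \ref{lem:step} thus yields $H_n\ge E+(b_{n-1}+(1-10\delta)Q)/L\ge E+b_n/L$, which proves the claim. If $N-Z\ge Q_0\delta^{-1/2}$, then $b_N\ge(1-11\delta)(N-Z)^2/2$. This is \eqref{eq:main}.

\smallskip\noindent
\textbf{Optimality.} Let $\nu=Z\delta_0$, let $N$ be as in the theorem, and let $n$ be the smallest integer with $E(n)=E(N)$. Then $k=N-n\ge1$, and $H_n$ has a ground state by the HVZ theorem. Zhislin's theorem \cite{Zhislin} states that $E(m)<E(m-1)$ for $1\le m<Z+1$, so $n\ge Z$. By averaging over the unit sphere we find distinct unit vectors $e_1,\dots,e_k$ with $\sum_{i<j}|e_i-e_j|^{-1}\le k(k-1)/2$.

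Let $\ell\to\infty$. We cut off the ground state of $H_n$ to $|X|_\infty\le\ell^{2/3}$, which costs $O(\ell^{-4/3})$. We then add one electron in each ball $B(\ell e_j,\ell^{2/3})$, with kinetic energy $O(\ell^{-4/3})$. On the support of the resulting state $L=(1+o(1))\ell$, and its energy is at most
$$
E(N)+\frac{k(n-Z)+k(k-1)/2+o(1)}\ell\le E(N)+\frac{(N-Z)^2+o(1)}{2\ell}.
$$
Hence no factor larger than $1$ is possible in \eqref{eq:main}.
\end{proof}

\end{document}
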